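\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Kb}{\overline{K}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rad}{rad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{BL}{Bombieri--Lang (BL)}

\title{Malle's Upper Bound and Average Class Group Torsion\\ from Bombieri--Lang}
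\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We deduce sharp upper bounds in number field counting from the Bombieri--Lang statement on rational points of varieties of general type, a proof of which was announced this month. For every $n$, a number field has $O(X^{1+\epsilon})$ extensions of degree $n$ with discriminant of norm at most $X$. Only $O(X^{1/2+\epsilon})$ of them have a Galois group with no transposition. This is Malle's predicted upper bound for every $S_n$ and every $A_n$. For every integer $\ell$, the two bounds remain true when each field $L$ is weighted by $|\Cl(L)[\ell]|^2$ and by $|\Cl(L)[\ell]|$ respectively. So $\ell$-torsion has average size $O(X^\epsilon)$ over quadratic, cubic, quartic and quintic fields, and Malle's upper bound holds for all dihedral groups. For odd $\ell$ we also obtain $|\Cl(F)[\ell]|\ll|D|^{1/2-1/\ell+\epsilon}$ for every quadratic field $F$ of discriminant $D$.
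\end{abstract}

\section{Introduction}

Fix a number field $K$ and a transitive group $G\subset S_n$, $n\ge2$. Let $\mathcal F(K,G;X)$ be the set of degree $n$ extensions $L/K$ inside $\Kb$ with $\Nm\disc(L/K)\le X$ such that $\Gal(\Kb/K)$ permutes the $K$-embeddings of $L$, suitably numbered, with image $G$. Write $N(K,G;X)$ for its size. The index $\ind(g)$ of a permutation is $n$ minus its number of cycles, and $a(G)$ is the least index of a nontrivial element of $G$.

\begin{conjecture}[Malle \cite{Mal}, weak form]
$X^{1/a(G)}\ll N(K,G;X)\ll X^{1/a(G)+\epsilon}$ for all $\epsilon>0$.
\end{conjecture}

The upper bound is known in several cases, including:
\begin{itemize}
\item abelian groups \cite{Wri}, and more generally nilpotent groups \cite{KM,Alb};
\item $S_3$, $S_4$ and $S_5$ \cite{DH,DW,Bha4,Bha5,BSW};
\item many groups whose elements of least index generate a proper subgroup \cite{ARWW}.
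\end{itemize}

Much less is known about the number $N_{K,n}(X)$ of all degree $n$ extensions with $\Nm\disc(L/K)\le X$. A conjecture attributed to Linnik says that it grows linearly. Schmidt's exponent $(n+2)/4$ \cite{Sch} was improved for large $n$ by Ellenberg--Venkatesh \cite{EV06}, Couveignes \cite{Cou} and Lemke Oliver--Thorne \cite{LOT}. The last of these gives $N_{\Q,n}(X)\ll X^{c(\log n)^2}$.

For solvable groups, Alberts \cite{Alb} reduced Malle's upper bound to an Average Torsion Conjecture. It asserts that for a fixed finite abelian group $A$, the mean of $|\Hom(\Cl(L),A)|$ over natural families of fields is $O(X^\epsilon)$. For general $A$ this has been out of reach even for quadratic fields.

We approach both problems through the following statement.

\begin{BL}
On a variety of general type and positive dimension over a number field, the rational points are not Zariski dense.
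\end{BL}

A proof of BL was announced by Alp\"oge and collaborators on 7 December 2026 \cite{Alp}, and a uniform version is already used as a theorem in \cite{BP}. We have not verified that proof, so we list BL as a hypothesis in every result that needs it. It is our only input from outside the established literature. If the announcement stands, all the results below are unconditional. No height inequality and no hypothesis on $L$-functions is used.

\begin{theorem}\label{thm:intro}
Assume BL. Let $\ell$ and $s$ be positive integers with $s\cdot a(G)\ge2$. Then for every $\epsilon>0$,
\[
\sum_{L\in\mathcal F(K,G;X)}|\Cl(L)[\ell]|^{s}\ll_{K,n,\ell,s,\epsilon}X^{s/2+\epsilon}.
\]
\end{theorem}

When $s\cdot a(G)=2$ the exponent is Malle's $1/a(G)$. The group $G$ need not be solvable.

\subsection{Results on Counting Fields}

Taking $\ell=1$ gives the following.

\begin{corollary}\label{cor:count}
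Assume BL.
\begin{enumerate}
\item[(a)] $N_{K,n}(X)\ll X^{1+\epsilon}$ for every $n$.
\item[(b)] $N(K,G;X)\ll X^{1/2+\epsilon}$ if $G$ contains no transposition.
\item[(c)] Malle's upper bound holds whenever $a(G)\le2$, in particular for all $S_n$ and $A_n$.
\item[(d)] $N_{K,n}(X)=X^{1+o(1)}$ whenever $n$ is divisible by $2$, $3$ or $5$.
\end{enumerate}
\end{corollary}

With $\ell>1$ we also reach solvable groups for which $a(G)$ is arbitrarily large.

\begin{corollary}\label{cor:solvable}
Assume BL. Suppose that $G$ has an abelian normal subgroup $A$ such that either
\begin{enumerate}
\item[(a)] $[G:A]=2$ and the dual $\widehat A$ is generated by two elements as a $G$-module, or
\item[(b)] $[G:A]=3$ and $\widehat A$ is generated by one element as a $G$-module.
\end{enumerate}
Then $O(Y^{1+\epsilon})$ Galois $G$-extensions of $K$ have product of ramified primes of norm at most $Y$. Hence Malle's upper bound holds for $G$ in every faithful transitive representation.
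\end{corollary}

This covers all dihedral and dicyclic groups, the groups $C_p\rtimes C_3$, and $A_4$. For odd primes $p$, Kl\"uners \cite{Klu} proved the lower bound for $D_p$ over $\Q$, and he derived the upper bound from the Cohen--Lenstra heuristics. So BL gives the whole weak conjecture for these groups.

\begin{corollary}\label{cor:mult}
Assume BL. Let $m_n(D)$ be the number of degree $n$ fields of discriminant $D$. Then $\sum_{|D|\le X}m_n(D)^2\ll X^{1+\epsilon}$. In particular $m_n(D)\ll|D|^{1/2+\epsilon}$.
\end{corollary}

\subsection{Results on Class Group Torsion}

\begin{corollary}\label{cor:torsion}
Assume BL. Let $2\le n\le5$, and let $A$ be a finite abelian group with at most two generators. The mean of $|\Hom(\Cl(L),A)|$ over the degree $n$ extensions $L/K$ with $\Nm\disc(L/K)\le X$ is $O(X^\epsilon)$. For each $\ell$ and $\delta>0$, only $O(X^{1-2\delta+\epsilon})$ of these fields have $|\Cl(L)[\ell]|\ge X^\delta$.
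\end{corollary}

For comparison, over imaginary quadratic fields Heath-Brown--Pierce \cite{HBP} bound the mean of $|\Cl(L)[\ell]|$ by $X^{1/2-3/(2\ell+2)+\epsilon}$ for primes $\ell\ge5$, and the mean of $|\Cl(L)[3]|^2$ by $X^{5/18+\epsilon}$. See also \cite{EPW}.

A variant of our argument applies to individual fields.

\begin{theorem}\label{thm:pointwise}
Assume BL. Let $\ell\ge3$ be odd. Every quadratic field $F$ of discriminant $D$ satisfies $|\Cl(F)[\ell]|\ll_{\ell,\epsilon}|D|^{1/2-1/\ell+\epsilon}$.
\end{theorem}

This doubles the saving $1/(2\ell)$ that Ellenberg--Venkatesh \cite{EV07} obtained under GRH; see \cite{FSW} for recent applications of zero-free half-planes to this problem. For $\ell=3$ the exponent is $1/6$, against $1/3$ in \cite{EV07} and about $0.3193$ in \cite{CK}.

\subsection{The Method and Its Sources}

A field, or a field with an ideal class, gives a lattice in a twisted form of a representation $V$ of a finite group $\Gamma$. The lattice vectors map to rational points of $V/\Gamma$. We take $k$ such lattices at once, for large $k$, and evaluate a list of invariant forms on $V^k$. The sum of their degrees is chosen just above $\dim V^k$, which makes the level sets in $V^k/\Gamma^k$ of general type. BL then bounds the number of points on each level set. Counting the possible levels loses a power of $X$ that does not depend on $k$, and taking $k$-th roots reduces this loss to $X^\epsilon$.

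Several of the ingredients are due to others.
\begin{itemize}
\item Counting fields through invariants of lattice vectors goes back to \cite{Sch,EV06}.
\item The link between Malle's exponent and the singularities of $V/\Gamma$ comes from Wood--Yasuda \cite{WY}. Yasuda \cite{Yas} related it conjecturally to Manin's conjecture.
\item The passage from BL to uniform bounds is due to Caporaso--Harris--Mazur \cite{CHM}, Abramovich--Voloch \cite{AV} and Abramovich \cite{Abr}.
\item The closest work that we know is by Ben-Porath \cite{BP}. That paper applies uniform Bombieri--Lang to $\A^n/G$ in order to count integer polynomials of bounded height with a given Galois group.
\end{itemize}

\subsection{Layout of the Paper}

Section \ref{sec:def} defines the lattices and states Theorem \ref{thm:main}, from which Theorem \ref{thm:intro} follows. Section \ref{sec:lemmas} contains three lemmas, and Section \ref{sec:main} proves Theorem \ref{thm:main}. Section \ref{sec:cor} proves Theorem \ref{thm:intro} and the corollaries, and Section \ref{sec:pointwise} proves Theorem \ref{thm:pointwise}. Section \ref{sec:remarks} describes what the method does not reach.

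\section{Main Definitions and Statement of the Main Result}\label{sec:def}

Put $\kappa=[K:\Q]$ and $G_K=\Gal(\Kb/K)$, regard $\Kb$ as a subfield of $\C$, and let $\overline{\Z}$ be the ring of algebraic integers. Extend the $\kappa$ complex embeddings of $K$ to embeddings $\tau_1,\dots,\tau_\kappa:\Kb\to\C$. A variety is of general type if a smooth projective model has big canonical class.

\begin{definition}
A \textbf{monomial group} over $K$ is a finite $G_K$-stable subgroup $\Gamma\subset\GL_N(\Kb)$ in which each element is a diagonal matrix of roots of unity times a permutation matrix. If a matrix $\gamma$ of finite order has eigenvalues $e^{2\pi i\theta_j}$ with $0\le\theta_j<1$, its \textbf{age} is $\age(\gamma)=\sum_j\theta_j$.
\end{definition}

\begin{definition}\label{def:lattice}
A \textbf{$\Gamma$-lattice} is a subgroup $\Lambda\subset\overline{\Z}^N$, free of rank $N\kappa$, with two properties.
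\begin{enumerate}
\item[(a)] For each $\sigma\in G_K$ there is $\gamma_\sigma\in\Gamma$ such that $\sigma(v)=\gamma_\sigma v$ for all $v\in\Lambda$.
\item[(b)] For a basis $b_1,\dots,b_{N\kappa}$ of $\Lambda$, the square matrix with columns $(\tau_1b_j,\dots,\tau_\kappa b_j)$ is invertible.
\end{enumerate}
We write $\|\Lambda\|$ for the absolute value of the determinant in (b), and call the $\Q$-vector space $\Q\Lambda$ the \textbf{span} of $\Lambda$.
\end{definition}

By (a), $\|\Lambda\|$ does not depend on the chosen extensions $\tau_i$. The basic example is the ring of integers of an extension $L/K$, placed in $\overline{\Z}^n$ by its $K$-embeddings. In that case $\|\Lambda\|=|\disc(L/\Q)|^{1/2}$.

\begin{theorem}\label{thm:main}
Assume BL. Let $\Gamma$ be a monomial group over $K$ such that $\age(\gamma)\ge1$ for all $\gamma\ne1$. Then the $\Gamma$-lattices with $\|\Lambda\|\le X$ have $O_{K,\Gamma,\epsilon}(X^{1+\epsilon})$ different spans.
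\end{theorem}

\section{Technical Lemmas}\label{sec:lemmas}

The first lemma supplies lattice vectors. It makes no assumption on ages.

\begin{lemma}\label{lem:box}
Let $\Gamma$ be a monomial group over $K$, and let $X\ge1$. Each $\Gamma$-lattice $\Lambda$ with $\|\Lambda\|\le X$ has a finite subset $\mathcal B(\Lambda)$ with the following properties. The implied constants depend only on $N$ and $\kappa$.
\begin{enumerate}
\item[(i)] $|\mathcal B(\Lambda)|\gg X^{2N\kappa-1}$, and all conjugates of all coordinates of its elements are $O(X^2)$.
\item[(ii)] Let $P$ be a nonzero polynomial on $(\Kb^N)^k$, and let $\Lambda_1,\dots,\Lambda_k$ be such lattices. If $X$ is large in terms of $\deg P$, $N$ and $\kappa$, then $P$ is nonzero on at least half of $\mathcal B(\Lambda_1)\times\dots\times\mathcal B(\Lambda_k)$.
\end{enumerate}
Moreover, a vector with trivial stabilizer in $\Gamma$ that lies in a $\Gamma$-lattice determines the span of that lattice.
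\end{lemma}

\begin{proof}
Put $\langle v,w\rangle=\sum_i\langle\tau_iv,\tau_iw\rangle$, using the standard Hermitian form on $\C^N$. The complex conjugate of $\tau_i$ equals $\tau_{i'}\sigma$ for some $\sigma\in G_K$, where $i\mapsto i'$ is a permutation. The matrix $\tau_{i'}(\gamma_\sigma)$ is unitary, so for $v,w\in\Lambda$ the conjugate of $\langle\tau_iv,\tau_iw\rangle$ is $\langle\tau_{i'}v,\tau_{i'}w\rangle$. Hence the form is real on $\Lambda$, and it makes $\Lambda$ a Euclidean lattice of covolume $\|\Lambda\|$.

By Definition \ref{def:lattice}(a), every conjugate of a coordinate of $v\in\Lambda$ has the same absolute value as a coordinate of some $\tau_iv$. It is therefore at most $|v|$ in absolute value. The coordinates are algebraic integers, so $|v|\ge1$ when $v\ne0$. Reduction theory gives a basis with $\prod_j|b_j|\ll X$, and hence $|b_j|\ll X$ for each $j$. Set
\[
\mathcal B(\Lambda)=\Big\{\sum_jn_jb_j:\ n_j\in\Z,\ |n_j|\le X^2/|b_j|\Big\}.
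\]
Each $n_j$ takes at least $X^2/|b_j|\gg X$ values, and (i) follows.

By Definition \ref{def:lattice}(b), $\Lambda$ generates $\Kb^N$ over $\Kb$. So $P$ becomes a nonzero polynomial of degree at most $\deg P$ in the coefficients $n_j$ of the $k$ vectors. By the Schwartz--Zippel lemma it vanishes on a proportion $O(\deg P/X)$ of the product. This proves (ii).

Finally, let $V=\{w\in\Kb^N:\sigma(w)=\gamma_\sigma w\text{ for all }\sigma\in G_K\}$. Elements of $V$ that are independent over $K$ are independent over $\Kb$, as one sees by applying $G_K$ to a shortest relation. Thus $\dim_\Q V\le N\kappa$, and so $V=\Q\Lambda$. A vector of $\Lambda$ with trivial stabilizer determines every $\gamma_\sigma$, and hence determines $V$.
\end{proof}

The second lemma is the only place where BL is used. It is a variant of the uniformity results of \cite{CHM,AV}, and it rests on two facts.

\begin{enumerate}
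\item[(F1)] (Abramovich \cite[Theorem 0.1]{Abr}.) Let $\mathcal Y\to S$ be a smooth projective family of positive-dimensional varieties of general type over an irreducible base. Then some fibered power $\mathcal Y^r_S$ has a dominant rational map to a positive-dimensional variety of general type. If the family is defined over $\overline{\Q}$, then by specialization the map and its target may be taken over $\overline{\Q}$.

\item[(F2)] Let $Z_0$ be of general type over an algebraically closed field $E$ of characteristic zero. Let $Y$ be a positive-dimensional irreducible subvariety, defined over a larger algebraically closed field, that contains a point generic in $Z_0$ over $E$. Then $Y$ is of general type.
\end{enumerate}

Fact (F2) is the standard statement about subvarieties through a very general point. To see it, spread $Y$ out to a family dominating $Z_0$, and restrict the family to a general complete intersection in the base so that it becomes generically finite over $Z_0$. The total space is then of general type, and adjunction gives the same for the fibers.

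\begin{lemma}\label{lem:uniform}
Assume BL. Let $\Phi:Z\to T$ be a dominant morphism of geometrically integral varieties over $K$ whose geometric generic fiber is irreducible and of general type. Then there are a nonempty open set $U\subset Z$ and a constant $C$ such that
\[
|U(K)\cap\Phi^{-1}(t)|\le C\qquad\text{for all }t\in T(K).
\]
\end{lemma}

\begin{proof}
Suppose not. List the proper closed subsets of $Z$ defined over $K$ as $Z_1,Z_2,\dots$. For each $j$ there is a set $A_j$ of $j$ rational points that lie in one fiber and avoid $Z_1\cup\dots\cup Z_j$. Fix a nonprincipal ultrafilter on the positive integers. Let $K^*$ be the ultrapower of $K$, and let $A\subset Z(K^*)$ be the ultraproduct of the $A_j$.

The set $A$ is infinite and lies in the fiber over a single point $t\in T(K^*)$. Each of its points is generic in $Z$ over $K$. So $t$ is generic in $T$, and each point of $A$ is generic in $\Phi^{-1}(t)$ over $K(t)$.

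Let $Y$ be a positive-dimensional component of the Zariski closure of $A$ over $K^*$. The rational points $A\cap Y$ are dense in $Y$, so $Y$ is geometrically irreducible. By (F2) it is of general type. Choose a finitely generated field $F$ with $K\subset F\subset K^*$ over which $Y$ is defined. After resolving singularities and spreading out, $Y$ is birational to the generic fiber of a family $\mathcal Y\to S$ as in (F1), where $S$ is a $K$-variety with function field $F$.

Over a countable field, $Y$ has only countably many proper closed subsets, and no finite union of them contains $A\cap Y$. Ultraproducts are countably saturated, so some point of $A\cap Y$ avoids all of them. We can therefore choose $x_1,x_2,\ldots\in A\cap Y$ with $x_r$ generic in $Y$ over $F(x_1,\dots,x_{r-1})$.

The field $F(x_1,\dots,x_r)\subset K^*$ is the function field of $\mathcal Y^r_S$. Thus $\mathcal Y^r_S$ has a $K^*$-point that lies on no proper closed subset defined over $K$. If the $K$-points lay in such a subset, then so would the $K^*$-points. Hence $\mathcal Y^r_S(K)$ is Zariski dense for every $r$. By (F1), some positive-dimensional variety of general type has dense rational points over a number field. This contradicts BL.
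\end{proof}

The third lemma produces varieties of general type. The local calculation in its proof is that of the Reid--Tai criterion \cite{Rei,Tai}.

\begin{lemma}\label{lem:type}
Let $m\ge2$. Let $\Delta\subset\GL_M(\C)$ be a finite group whose nontrivial elements have age at least $1$ and order at most $m$. Let $\Phi_1,\dots,\Phi_\rho$ be $\Delta$-invariant forms of degree $m$ that define a smooth complete intersection in $\PP^{M-1}$, where
\[
\rho\le M-2\qquad\text{and}\qquad m\rho\ge M+m+2.
\]
For general $c\in\C^\rho$, put $W=\{v\in\A^M:\Phi_j(v)=c_j\text{ for all }j\}$. Then $W/\Delta$ is irreducible and of general type.
\end{lemma}

\begin{proof}
Let $\overline W\subset\PP^M$ be defined by the equations $\Phi_j=c_jx_0^m$, and let $H$ be its section by $x_0=0$. The variety $\overline W$ is smooth along $H$ by hypothesis, and smooth away from $H$ because $c$ is general. As a smooth complete intersection of positive dimension, it is irreducible. Since $m\ge2$ it lies in no hyperplane, so $\Delta$ acts faithfully on it.

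The top-degree form
\[
\omega=\frac{dv_1\wedge\dots\wedge dv_M}{d\Phi_1\wedge\dots\wedge d\Phi_\rho}
\]
has divisor $(m\rho-M-1)H$ on $\overline W$, and $\Delta$ acts on it through the determinant. Let $q$ be a multiple of $|\Delta|$, and let $P$ be an invariant polynomial of degree at most $q$ that is nonzero on $W$. Then $\eta=P\omega^{\otimes q}$ is invariant, and $\operatorname{div}\eta\ge qmH$.

For large $q$ these polynomials $P$ generate the function field of $W/\Delta$. It therefore suffices to show that each $\eta$ is regular on a smooth projective model of $W/\Delta$.

Let $\nu_0$ be a divisorial valuation of $\C(W)^\Delta$. Let $\nu$ be an extension to $\C(W)$, normalized to have value group $\Z$, and let $r$ be the ramification index. The inertia group is cyclic of order $r$, so $r\le m$. The Hurwitz formula gives
\[
\ord_\nu(\eta)+q=r\,(\ord_{\nu_0}(\eta)+q).
\]
We must therefore prove that $\ord_\nu(\eta)+q\ge qr$.

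Since $\overline W$ is smooth, $\ord_\nu(\eta)\ge qm\,\nu(H)\ge0$. This proves the inequality when $r=1$, and also when the center of $\nu$ lies in $H$.

Now suppose that $r>1$ and that the center meets $W$. Let $\zeta=e^{2\pi i/r}$, and let $\gamma$ be the generator of inertia that multiplies a uniformizer by $\zeta$ to first order. A nonzero function $f$ with $f\circ\gamma=\zeta^af$ then has $\nu(f)\equiv a\pmod r$. Choose linear coordinates with $v_i\circ\gamma=\zeta^{a_i}v_i$ and $0\le a_i<r$. Then
\[
\nu(v_i)\ge a_i\qquad\text{and}\qquad\sum_ia_i=r\age(\gamma)\ge r.
\]

The function $\partial\Phi_j/\partial v_i$ has eigenvalue $\zeta^{-a_i}$, so it vanishes at the center unless $a_i=0$. By smoothness, some $\rho\times\rho$ minor $J$ of the Jacobian matrix is a unit at the center. This minor can only involve columns with $a_i=0$. Let $I$ be the set of the remaining columns. Up to a constant,
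\[
\omega=J^{-1}\prod_{i\in I}v_i\cdot\bigwedge_{i\in I}\frac{dv_i}{v_i}.
\]
A wedge of logarithmic differentials has at most a simple pole, so $\ord_\nu(\omega)+1\ge\sum_{i\in I}a_i\ge r$. Since $\nu(P)\ge0$, the required inequality follows.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Put $m=|\Gamma|$. If $m=1$ there is only one span, so assume that $m\ge2$. Fix a large integer $k$ and set
\[
M=kN,\qquad\Delta=\Gamma^k\subset\GL_M(\Kb),\qquad\rho=\Big\lceil\frac{M+m+2}{m}\Big\rceil.
\]
Then $\rho\le M-2$ and $m\rho\le kN+2m+2$. Ages add over the $k$ factors, so every nontrivial element of $\Delta$ has age at least $1$. Its order divides $m$.

The $\Delta$-invariant forms of degree $m$ have no common zero in $\PP^{M-1}$. Indeed, suppose that $v=(v_1,\dots,v_k)$ has $v_i\ne0$. Choose a linear form $\lambda$ with no zero on the orbit $\Gamma v_i$. Then $\prod_{\gamma\in\Gamma}\lambda(\gamma x_i)$ is an invariant form in $x=(x_1,\dots,x_k)$ that is nonzero at $v$.

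Because $\Gamma$ is $G_K$-stable, the ring of invariants is defined over $K$. By Bertini's theorem we can choose invariant forms $\Phi_1,\dots,\Phi_\rho$ of degree $m$, with coefficients in $\mathcal O_K$, that define a smooth complete intersection.

Let $\pi:\A^M\to Z=\A^M/\Delta$ be the quotient map, which is defined over $K$. By Lemma \ref{lem:type}, the geometric generic fiber of
\[
\Phi=(\Phi_1,\dots,\Phi_\rho):Z\longrightarrow\A^\rho
\]
is irreducible and of general type. Let $U$ and $C$ be given by Lemma \ref{lem:uniform}. Fix a nonzero polynomial $P$ that vanishes on $\pi^{-1}(Z\setminus U)$ and on the fixed space of every nontrivial element of $\Delta$. None of these choices depends on $X$.

Let $X$ be large, and take $\mathcal N$ lattices with $\|\Lambda\|\le X$ and different spans. Let $\mathcal V$ be the set of $v$ with $P(v)\ne0$ that lie in $\mathcal B(\Lambda_1)\times\dots\times\mathcal B(\Lambda_k)$ for some $k$-tuple of these lattices. Each component of such a $v$ has trivial stabilizer in $\Gamma$, so $v$ determines the tuple. Lemma \ref{lem:box} gives
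\begin{equation}\label{eq:lower}
|\mathcal V|\gg\big(\mathcal N X^{2N\kappa-1}\big)^k.
\end{equation}

For $v\in\mathcal V$, every Galois conjugate of $v$ over $K$ lies in the orbit $\Delta v$. Hence $\pi(v)\in U(K)$. Each value $\Phi_j(v)$ is an element of $\mathcal O_K$ whose conjugates are all $O(X^{2m})$, so $\Phi(v)$ takes $O(X^{2m\kappa\rho})$ values. Each value comes from at most $C$ points of $U(K)$, and so from at most $C|\Delta|$ vectors $v$. Therefore
\begin{equation}\label{eq:upper}
|\mathcal V|\ll X^{2m\kappa\rho}\le X^{2\kappa(kN+2m+2)}.
\end{equation}
Comparing \eqref{eq:lower} with \eqref{eq:upper} and taking $k$-th roots gives
\[
\mathcal N\ll_{K,\Gamma,k}X^{1+4\kappa(m+1)/k}.
\]
Since $k$ can be taken arbitrarily large, the theorem follows. \qed

\section{Proofs of Theorem \ref{thm:intro} and the Corollaries}\label{sec:cor}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
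Let $\Gamma\subset\GL_{sn}(\Kb)$ consist of the block diagonal matrices
\[
\operatorname{diag}(E_1P_g,\dots,E_sP_g).
\]
Here $P_g$ is the permutation matrix of an element $g\in G$, and each $E_i$ is a diagonal matrix of $\ell$-th roots of unity with determinant $1$. This is a monomial group over $K$.

We first check the ages. Take a cycle of $g$ of length $c$, on which the entries of $E_i$ have product $e^{2\pi i\theta}$ with $0\le\theta<1$. It contributes the eigenvalues $e^{2\pi i(\theta+j)/c}$ for $0\le j<c$, and so it contributes $\theta+(c-1)/2$ to the age. If $g\ne1$, the age is therefore at least $s\ind(g)/2\ge1$. If $g=1$, the matrix has determinant $1$, so its age is an integer, and this integer is positive unless the matrix is the identity.

For a number field $L$, let $\Sel(L)\subset L^\times/L^{\times\ell}$ be the finite group of classes of elements that generate the $\ell$-th power of a fractional ideal. It maps onto $\Cl(L)[\ell]$. For an extension $L/K$, let $\Sel_0(L)$ be the kernel of the norm map $\Sel(L)\to\Sel(K)$. Then
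\begin{equation}\label{eq:sel}
|\Cl(L)[\ell]|\le|\Sel(K)|\cdot|\Sel_0(L)|.
\end{equation}

Let $L\in\mathcal F(K,G;X)$. Number its $K$-embeddings $\iota_1,\dots,\iota_n$ so that $G_K$ acts through $G$ and $\iota_1$ is the inclusion. Represent a class in $\Sel_0(L)$ by an element $\alpha$, with $(\alpha)=\mathfrak a^\ell$ and $\Nm_{L/K}\alpha=b^\ell$ for some $b\in K$. Choose roots $\beta_j^\ell=\iota_j(\alpha)$ with $\prod_j\beta_j=b$, and put
\begin{equation}\label{eq:lattice}
\Lambda(\alpha)=\{(\iota_1(\xi)\beta_1,\dots,\iota_n(\xi)\beta_n):\xi\in\mathfrak a^{-1}\}.
\end{equation}
The coordinates are algebraic integers because $\xi^\ell\alpha\in\mathcal O_L$.

If $\sigma\in G_K$ satisfies $\sigma\iota_j=\iota_{g(j)}$ for all $j$, then $\sigma\beta_j=\zeta_j\beta_{g(j)}$ for some $\ell$-th roots of unity $\zeta_j$. Their product is $1$ because $b\in K$. Also,
\[
\|\Lambda(\alpha)\|=|\disc(L/\Q)|^{1/2}\,(\Nm\mathfrak a)^{-1}\,|\Nm_{L/\Q}\alpha|^{1/\ell}=|\disc(L/\Q)|^{1/2}.
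\]
So any $s$ classes $\alpha_1,\dots,\alpha_s\in\Sel_0(L)$ give a $\Gamma$-lattice $\Lambda=\Lambda(\alpha_1)\oplus\dots\oplus\Lambda(\alpha_s)$ with $\|\Lambda\|\ll X^{s/2}$.

Project $\Q\Lambda$ to the first coordinate of the $i$-th block. The image is $L\cdot\alpha_i^{1/\ell}$. The ratios of its nonzero elements recover $L$, and their $\ell$-th powers recover the class of $\alpha_i$. Thus different tuples $(L,\alpha_1,\dots,\alpha_s)$ give different spans. Theorem \ref{thm:main} yields $\sum_L|\Sel_0(L)|^s\ll X^{s/2+\epsilon}$, and \eqref{eq:sel} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
Take $\ell=1$. The case $s=2$, summed over $G$, gives (a). A group with no transposition has $a(G)\ge2$, so the case $s=1$ gives (b). Part (c) follows from (a) and (b).

For (d), let $p\in\{2,3,5\}$ divide $n$, and fix an extension $F/K$ of degree $n/p$. The degree $p$ extensions of $F$ already give $N_{K,n}(X)\gg X$, by \cite{Wri,DW,BSW}.
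\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:solvable}]
Let $p=[G:A]$ and $s=2/(p-1)$, and let $\ell$ be the exponent of $A$. For an extension $L/K$, write $\rad(L)$ for the norm of the product of the finite primes of $K$ that ramify in $L$. A cyclic extension $F/K$ of degree $p$ has $\Nm\disc(F/K)\ll\rad(F)^{p-1}$. Also $a(C_p)=p-1$. Theorem \ref{thm:intro} therefore gives
\begin{equation}\label{eq:rad}
\sum_{\rad(F)\le Y}|\Cl(F)[\ell]|^s\ll Y^{1+\epsilon}.
\end{equation}

Let $L/K$ be a Galois $G$-extension, and put $F=L^A$. Choose $s$ characters that generate $\widehat A$ as a $G$-module. The conjugates of their kernels meet trivially, so $L$ is the Galois closure over $K$ of the field that these characters cut out. Hence $L$ is determined by $F$ and by $s$ homomorphisms $G_F\to\Z/\ell\Z$.

Let $S$ be a finite set of primes of $K$. By class field theory, the number of such homomorphisms that are unramified at all finite primes not above $S$ is at most $C^{|S|+1}|\Cl(F)[\ell]|$, where $C$ depends only on $K$ and $\ell$; see \cite[Lemma 3.2]{Alb}. Given $F$, there are $O(Y/\rad(F))$ choices for the set $S$ of primes ramified in $L$, and for each of them $C^{|S|}\ll Y^\epsilon$. The number of $L$ with $\rad(L)\le Y$ is therefore
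\[
\ll Y^{1+s\epsilon}\sum_{\rad(F)\le Y}\frac{|\Cl(F)[\ell]|^s}{\rad(F)}\ll Y^{1+(s+1)\epsilon},
\]
by \eqref{eq:rad} and partial summation.

In a faithful transitive representation, each ramified prime divides the discriminant to exponent at least $a(G)$. Taking $Y=X^{1/a(G)}$ gives Malle's upper bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mult}]
Take $K=\Q$, and let $\Gamma\subset\GL_{2n}$ consist of the pairs of permutation matrices of equal sign. Its elements have determinant $1$, so the nontrivial ones have age at least $1$.

Suppose that $L_1$ and $L_2$ both have discriminant $D$. An element $\sigma\in G_\Q$ permutes the embeddings of each field with sign $\sigma(\sqrt D)/\sqrt D$. So $\mathcal O_{L_1}\oplus\mathcal O_{L_2}$ is a $\Gamma$-lattice with $\|\Lambda\|=|D|$, and its span determines $L_1$ and $L_2$. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:torsion}]
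If $\ell$ is the exponent of $A$, then $|\Hom(\Cl(L),A)|\le|\Cl(L)[\ell]|^2$. Apply Theorem \ref{thm:intro} with $s=2$, and divide by $N_{K,n}(X)\gg X$ \cite{Wri,DW,BSW}. The last assertion follows from Markov's inequality.
\end{proof}

\section{Proof of Theorem \ref{thm:pointwise}}\label{sec:pointwise}

We now fix the field and use only those invariants that are divisible by $\sqrt D$, since they take fewer values. Fix a large integer $k$ and put $\rho=\lfloor2k/\ell\rfloor+1$, so that $\rho<k$. Let
\[
Z=\big\{(d,(x_i,y_i,z_i)_{i\le k}):\ d\ne0,\ \ x_i^2-dy_i^2=4z_i^\ell\ \text{ for all }i\big\}.
\]
Choose an integer $\rho\times k$ matrix $(c_{ji})$ whose maximal minors are all nonzero, and put $\Psi_j=\sum_ic_{ji}y_i$.

\begin{lemma}\label{lem:pointwise}
There is a linear form $\lambda$ in the $x_i,y_i,z_i$, with integer coefficients, such that the geometric generic fiber of $\Phi=(d,\Psi_1,\dots,\Psi_\rho,\lambda):Z\to\A^{\rho+2}$ is irreducible and of general type.
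\end{lemma}

\begin{proof}
Let $W$ be the geometric generic fiber of $(d,\Psi_1,\dots,\Psi_\rho)$, viewed as a variety over $\C$. On $W$, the point $y=(y_i)$ ranges over an affine space $E$ of dimension $k-\rho$. By the condition on minors, the $k$ hyperplanes $y_i=0$ and the hyperplane at infinity are in general position in the projective closure of $E$. The map $W\to E$ is flat, and its fiber over $y$ is the product of the irreducible curves
\[
C_{y_i}:\quad x^2=4z^\ell+dy_i^2.
\]
So $W$ is irreducible, and so, for the same reason, is $Z$.

Let $dy$ be a translation-invariant volume form on $E$, and put $\omega=dy\wedge\bigwedge_idz_i/x_i$. Since $\ell\ge3$, the form $dz/x$ is holomorphic on the smooth completion of $C_1$. The substitution $x=y_ix'$, $z=y_i^{2/\ell}z'$ then gives
\[
\int_W|\omega|^2=\text{const}\cdot\int_E\prod_{i=1}^k|y_i|^{-2(1-2/\ell)}\,|dy|^2.
\]
The multivalued form $\prod_iy_i^{2/\ell-1}\,dy$ has a pole of order $1-2/\ell$ along each hyperplane $y_i=0$. Along the hyperplane at infinity its pole has order $1+2k/\ell-\rho$. Both orders are less than $1$ and the hyperplanes cross normally, so the integral converges.

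A square-integrable rational form of top degree has no poles. Hence $\omega$ is regular on a resolution $W'$ of the closure of $W$ in $\PP^{3k}$, and $K_{W'}$ is effective. Let $H\subset W'$ be the pullback of a general hyperplane. It is smooth and irreducible by Bertini's theorem, and its canonical class $(K_{W'}+H)|_H$ is big.

The hyperplanes with these properties include a dense open set. So we may choose $\lambda$ with integer coefficients such that the hyperplane $\lambda=c$ has them for generic $c$.
\end{proof}

Apply Lemma \ref{lem:uniform} to $\Phi$ over $\Q$, obtaining $U$ and $C$. Fix a polynomial $P$ that vanishes on $Z\setminus U$ and is divisible by $\prod_iz_i$, but does not vanish identically on $Z$. When $|D|$ is large, $P$ does not vanish identically on the fiber $d=D$ either.

Let $F$ be a quadratic field with such a discriminant $D$, and put $T=|\Cl(F)[\ell]|$. For each $\ell$-torsion class choose a representative $\mathfrak a$ with $\mathfrak a^\ell=(\alpha)$. Since $\ell$ is odd, $\Nm\alpha=b^\ell$ with $b=\pm\Nm\mathfrak a$. So \eqref{eq:lattice} defines a lattice $\Lambda(\alpha)\subset\overline{\Z}^2$ for a monomial group over $\Q$, and $\|\Lambda(\alpha)\|=|D|^{1/2}$. Lemma \ref{lem:box} with $X=|D|^{1/2}$ gives a set $\mathcal B(\Lambda(\alpha))$ of $\gg|D|^{3/2}$ vectors $(u,w)$, each with $u,w\ll|D|$.

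Such a vector has $u^\ell=\xi^\ell\alpha\in\mathcal O_F$ for some $\xi\in\mathfrak a^{-1}$, and $w^\ell$ is the conjugate of $u^\ell$. The numbers
\[
x=u^\ell+w^\ell,\qquad y=\frac{u^\ell-w^\ell}{\sqrt D},\qquad z=uw
\]
are therefore integers, and they satisfy
\[
x^2-Dy^2=4z^\ell,\qquad x,z\ll|D|^\ell,\qquad y\ll|D|^{\ell-1/2}.
\]
If $z\ne0$, then $(x,y)$ determines the ideal $(u^\ell)=(\xi\mathfrak a)^\ell$, and hence the class of $\mathfrak a$. It also determines $\xi$ up to at most $\ell$ choices.

These formulas map $\A^2$ onto the surface $x^2-Dy^2=4z^\ell$. So $P$ pulls back to a nonzero polynomial on $(\A^2)^k$ of degree at most $\ell\deg P$. By Lemma \ref{lem:box}(ii), the $k$-tuples of vectors give $\gg(T|D|^{3/2})^k$ distinct points of $U(\Q)$ with $d=D$.

On these points $\Phi$ takes $O(|D|^{(\ell-1/2)\rho+\ell})$ values, and each value is taken at most $C$ times. Since $\rho\le2k/\ell+1$, we obtain
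\[
T^k|D|^{3k/2}\ll|D|^{2k-k/\ell+2\ell}.
\]
Thus $T\ll_{\ell,k}|D|^{1/2-1/\ell+2\ell/k}$, and taking $k$ large proves the theorem. \qed

\section{Remarks on Possible Generalizations}\label{sec:remarks}

The age hypothesis in Theorem \ref{thm:main} cannot be dropped. For $\Gamma=\{\pm1\}\subset\GL_1$, the lattices $\Z\sqrt d$ give $\gg X^2$ spans.

The method also gains nothing when all ages exceed $1$, and this is why our results stop where they do. When $a(G)\ge3$ and Corollary \ref{cor:solvable} does not apply, Theorem \ref{thm:intro} gives the exponent $1/2$ in place of $1/a(G)$. For moments of order $s\ge3$ it gives $s/2$, where the expected exponent is at most $1$. For quadratic fields and odd $\ell$, Theorem \ref{thm:pointwise} improves $s/2$ to $1+(s-2)(1/2-1/\ell)$. In particular, we do not obtain the pointwise $\ell$-torsion conjecture or Malle's upper bound for all groups, and we prove no new lower bounds.

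The bound by ramified primes in Corollary \ref{cor:solvable} applies to every admissible ordering and every family of local conditions in the sense of \cite{Alb}. For those groups it gives the generalized weak Malle conjecture stated there.

The implied constants in this paper are ineffective, because Lemma \ref{lem:uniform} is proved by contradiction.

\end{document}
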